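# Hyperbolic 3-manifolds of bounded rank, without thickness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the injectivity radius hypothesis from the Biringer–Souto theory of hyperbolic 3-manifolds of bounded rank. A finite-volume manifold of rank $k$ is a chain of layers of bounded volume, separated by surfaces of area $O(k)$. It follows that the Heegaard genus is bounded in terms of the rank alone. So is the radius of any ball embedded in the convex core, which answers a question of McMullen.

## Introduction

All 3-manifolds are orientable and all hyperbolic manifolds are complete. The *rank* of $M$ is the least number of generators of $\pi_1M$.

**Previous results.** Biringer and Souto [BS] proved that if $\operatorname{rank}M\le k$ and $\operatorname{inj}M\ge\epsilon$, then the convex core of $M$ is a union of at most $n(k)$ product regions, thin 1-handles and building blocks. The diameters and topological types of the blocks are bounded in terms of $k$ and $\epsilon$. They deduce that the core is coarsely one-dimensional. They also bound, in terms of $k$ and $\epsilon$, the Heegaard genus and the radius $r_M$ of the largest ball embedded in the core.

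To my knowledge, the hypothesis $\operatorname{inj}M\ge\epsilon$ has been removed only for closed arithmetic manifolds, where Zevenbergen [Z] shows that it follows from the rank bound. Without that hypothesis, White [Wh] bounded the *smallest* injectivity radius of a closed $M$ in terms of its rank, and Bowditch [Bo1] bounded $r_M$ in terms of the homeomorphism type. Li [Li] showed that rank and Heegaard genus can differ. Two questions recorded in [BS] remained open: whether rank bounds Heegaard genus, and McMullen's 1989 question whether rank bounds $r_M$.

**New results.** None of the following theorems assumes anything about the injectivity radius, and cusps are allowed.

**Theorem A.** *There are a universal constant $c$ and a function $v$ such that every finite-volume hyperbolic 3-manifold $M$ of rank at most $k$ has a filtration $\emptyset=M_0\subset M_1\subset\dots\subset M_n=M$ by closed piecewise smooth regions with*
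$$\operatorname{area}(\partial M_j)\le ck,\qquad \operatorname{vol}(M_{j+1}\setminus M_j)\le v(k).$$

**Theorem B.** *There is a function $g$ such that every hyperbolic 3-manifold of rank at most $k$ is the interior of the union of a handlebody and a compression body, glued along a surface of genus at most $g(k)$. Every closed 3-manifold of rank at most $k$ also has Heegaard genus at most $g(k)$.*

**Theorem C.** *Every hyperbolic 3-manifold of rank at most $k$ satisfies $\cosh r_M\le 2g(k)$.*

Theorem A is the $\epsilon$-free counterpart of the geometric decomposition of [BS]. Area and volume replace diameter, since Margulis tubes can be arbitrarily large. Theorem B gives a finite list of topological pieces depending on $k$ alone. I do not reprove the finer metric description that [BS] gives in the thick case, and the functions $v$ and $g$ are not effective.

**Method.** We grow an immersed submanifold of $M$. Its boundary is controlled by an $L^2$-Betti number, which does not increase when thin parts or annuli are attached. This use of $L^2$-homology is modelled on the q-normality argument of Peterson and Thom [PT]. If the submanifold could not grow, a geometric limit would let us make it quasiconvex. That is impossible in a lattice unless it already covers $M$.

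## 1. Preliminaries

Until the end of §6, $M=\mathbb H^3/\Gamma$ has finite volume and rank at most $k$.

### Thin pieces and limits

Fix a Margulis constant so small that distinct lifts to $\mathbb H^3$ of components of the thin part are at distance at least 10. The *thin pieces* are those components that are cusps or tubes of radius at least 1. Their lifts are convex, and stabilizers of distinct lifts intersect trivially. A nontrivial element stabilizing no such lift has translation length bounded below.

Let $M^\circ$ be the complement of the interiors of the thin pieces, and $M^{th}$ the complement of their open 1-neighbourhoods. So $M^\circ$ is $M^{th}$ plus a collar.

Since $M^{th}$ has uniformly bounded geometry, it has a smooth triangulation $\tau$ that is uniformly bilipschitz to a complex of regular unit simplices [Bo2]. Fix one. Its valence is uniformly bounded. Each vertex of $\partial M^{th}$ lies on a uniformly short edge loop in $\partial M^{th}$ that is essential in $M$.

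For sequences $M_i$, fix a nonprincipal ultrafilter. Statements are meant for almost all $i$, and "bounded" means independently of $i$. Finitely many mutually divergent sequences of base points in $M_i^\circ$ give a geometric limit $M_\infty$, with one component for each sequence. Its fundamental groups may be infinitely generated. It inherits a triangulation and thin pieces, and the latter include all its cusps.

Each compact subset of $M_\infty$ embeds in $M_i$ by a smooth almost isometry respecting thin pieces. After a perturbation tending uniformly to zero, this embedding is simplicial on thick parts. We use the first version for measuring and the second for counting. In particular, on any compact set we may treat the limit triangulation as smooth.

### Cost

A *space over $M$* is a polyhedron $Y$ of finite homotopy type with a map to $M$. The *group* of a component is the image of its fundamental group in $\Gamma$. The component is *essential* if this group is nontrivial. A map is *1-connected* if it is bijective on components and surjective on their fundamental groups.

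Homology will have coefficients in the von Neumann algebra of $\Gamma$, and $\beta_j(Y)=\dim H_j(Y)$. These are the $L^2$-Betti numbers of the induced $\Gamma$-cover. We use the following standard facts [Lü]:

- Dimension is additive in exact sequences, and $\chi=\sum(-1)^j\beta_j$.
- $\beta_0$ is the number of inessential components.
- All $\beta_j$ vanish for an essential circle or torus, and hence for thin pieces.
- $\beta_3=0$ for an essential compact 3-manifold.

Let $\rho(Y)\ge0$ be the least value of $n+m-1$ such that $\Gamma$ is generated by $m$ elements together with conjugates of the groups of $n$ distinct essential components, one conjugate for each. Put
$$\operatorname{cost}(Y)=\beta_1(Y)+\rho(Y).$$
Thus $\operatorname{cost}(\emptyset)\le k-1$.

**Lemma 1.** *We have $\operatorname{cost}(Y')\le\operatorname{cost}(Y)$ in each of the following cases. In (a) and (b), also $\rho(Y')\le\rho(Y)$.*

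*(a) There is a 1-connected map $Y\to Y'$ over $M$, up to homotopy.*

*(b) $Y'$ is a homotopy pushout $Y\cup_SX$ over $M$, where $\beta_0(S)=0$ and $H_1(S)\to H_1(X)$ has cokernel of dimension zero.*

*(c) $Y'$ is obtained by deleting an inessential component, or an open edge that lies in no higher cell.*

*Proof.* Any map $Y\to Y'$ over $M$ gives $\rho(Y')\le\rho(Y)$: if two components merge, replace one of their groups by a conjugating element. In (a), $H_1(Y)\to H_1(Y')$ is onto. In (b), $H_1(Y',Y)=H_1(X,S)$ has dimension zero.

In (c), suppose both ends of the deleted edge lie on essential components of $Y'$. Then $\beta_1(Y')=\beta_1(Y)-1$ and $\rho(Y')\le\rho(Y)+1$. In all other cases neither term increases. ∎

### A theorem of Kapovich and Weidmann

For a nontrivial $H<\Gamma$, let $X(H)$ be the convex hull of the limit set of $H$ together with the points moved at most $\delta_0$ by some nontrivial element of $H$. Here $\delta_0$ is a suitable universal constant. The following is a special case of [KW, Theorem 2.4].

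**Theorem KW.** *There is $\kappa=\kappa(k)$ as follows. Suppose nontrivial subgroups $H_1,\dots,H_n$ and elements $h_1,\dots,h_m$ generate the freely indecomposable group $\Gamma$, where $2\le n+m\le k$. Then one can conjugate the $H_s$ and change the $h_t$, still generating $\Gamma$, so that one of the following holds:*

1. *$d(X(H_s),X(H_t))\le\kappa$ for some $s\ne t$;*
2. *$d(X(H_s),h_tX(H_s))\le\kappa$ for some $s,t$;*
3. *some $h_t$ moves some point at most $\kappa$.*

## 2. The growth step and Theorem A

Let $b=c_0k$, where $c_0$ is the universal constant of Lemma 5. Let $U$ be a compact 3-manifold, possibly empty or disconnected, with a PL immersion $f:U\to M$ whose boundary is in general position. Call $U$ *admissible* if $\operatorname{cost}(U)\le k-1$ and at most $b$ points of $\partial U$ map to the 1-skeleton of $\tau$.

Let $V(U)$ be the set of vertices in $f(U)$. For a vertex set $V$, let $\partial V$ be the set of edges joining it to its complement. Along an edge, the number of preimages changes only at points of $f(\partial U)$. So for admissible $U$:

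**(2.1)** $|\partial V(U)|\le b$. If $V(U)$ omits a vertex, then every vertex has at most $b$ preimages.

**Proposition 2.** *There is $D=D(k)$ such that, if $U$ is admissible and $V(U)$ omits a vertex, then some admissible $U'$ satisfies $|V(U')|>|V(U)|$ and $|V(U')\,\triangle\, V(U)|\le D$.*

We prove this in §§3–6.

*Proof of Theorem A.* Start from $U=\emptyset$ and iterate Proposition 2. We get vertex sets $V_0,\dots,V_n$, from the empty set to the full set, with $|\partial V_j|\le b$ and $|V_{j+1}\setminus V_j|\le D$.

We make them nested by the argument of Bienstock and Seymour [BiSe]. Among such sequences, minimize $\sum|\partial V_j|$ and then $\sum|V_j|$. We have $|\partial(V_j\cup V_{j+1})|\ge|\partial V_{j+1}|$, since otherwise the union could replace $V_{j+1}$. By submodularity, $|\partial(V_j\cap V_{j+1})|\le|\partial V_j|$. So the intersection can replace $V_j$, and minimality gives $V_j\subset V_{j+1}$.

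Let $M_j$ be the union of the dual cells of the vertices of $V_j$, extended radially from $\partial M^{th}$ into the tubes and cusps. The radial extension of a curve has area at most its length. The radial extension of a surface has volume at most half its area. Both bounds follow. ∎

Refining the nested sequence also gives:

**(2.2)** The vertices of $\tau$ can be ordered so that every initial segment $V$ has $|\partial V|\le w(k)$, for some function $w$.

## 3. Models

Suppose Proposition 2 is false, and take counterexamples $(M_i,U_i)$ for $D=i$. Then:

**(∗)** If the $U_i'$ are admissible and $|V(U_i')\triangle V(U_i)|$ is bounded, then $|V(U_i')|\le|V(U_i)|$. In particular, $V(U_i')$ omits a vertex.

Call an edge *bad* if it meets the image of $\partial U_i$. Choose base points so that each bad edge is at bounded distance from one of them.

In Lemma 3 we construct subpolyhedra $E_i\subset M_i$, which then stay fixed. They have two properties:

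- $E_i$ is the union of all thin pieces and a set $E_i^\circ\subset M_i^\circ$ whose frontier in $M_i^\circ$ is at bounded distance from the base points.
- The vertices of $E_i$ are those of $V(U_i)$ with at most $a_0$ omitted, where $a_0$ is a constant.

Write $E$ and $E^\circ$ for the limits in $M_\infty$.

Suppose a polyhedron $Y$ has a proper map to $M_\infty$ which, outside a compact set $Z\subset M_\infty$, is a homeomorphism onto $E$. Replace the part of $E_i$ over $Z$ by the part of $Y$ over $Z$. This gives a space $Y_i$ over $M_i$, the *transplant* of $Y$.

If a map $Y\to Y'$ over $M_\infty$ is 1-connected and is the identity outside a compact set, then $Y_i\to Y_i'$ is 1-connected. Indeed, the finitely many relative 0-cells and 1-cells deform into $Y$ by compact homotopies, and these transplant.

A **model** consists of a finite set of base points containing the original ones, and such a $Y$, subject to two conditions:

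- $Y$ contains a copy of $E$, mapping by the identity.
- The transplants $Y_i$ have only essential components and have cost at most $k-1$.

Write $\rho(Y)$ for the almost everywhere constant value $\rho(Y_i)$.

**Lemma 3.** *There are sets $E_i$ as above for which a model exists.*

*Proof.* We suppress $i$.

*Step 1: simplify $U$.* A *cell* is a simplex of $\tau$ or the closed 1-neighbourhood of a thin piece. The *sheets* over a cell $\sigma$ are the components $X$ of $f^{-1}(\sigma)$. Then $U$ is the homotopy colimit of its sheets, ordered by inclusion.

Let $\sigma_X$ be the cover of $\sigma$ corresponding to the image of $\pi_1X$. The lifts $X\to\sigma_X$ are compatible and 1-connected. By Lemma 1(a), we may replace $U$ by the homotopy colimit of the $\sigma_X$.

To describe this space, let $K$ be the order complex of the sheets over simplices. It maps to the barycentric subdivision of $\tau$. Call the components of the part of $K$ over $\partial M^{th}$ *patches*. Up to homotopy, our space consists of $K$ and some covers of thin pieces, to which the patches are attached by mapping cylinders.

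By Lemma 1(b), we may add one copy of every thin piece and collapse each non-simply connected cover onto that copy. Simply connected covers can be replaced by points. An inessential patch is attached by a null-homotopic map, so its cylinder can be replaced by a cone and an edge.

Let $K_0\subset K$ be spanned by the sheets meeting the preimage of the 1-skeleton. All other sheets lie over triangles or tetrahedra, so $K$ is $K_0$ with a graph attached. By Lemma 1(c), we obtain a space $Y'$ of cost at most $k-1$. It consists of $K_0$, the thin pieces, the cylinders on essential patches, and the cones on inessential patches in $K_0$.

By (2.1), $K_0$ has boundedly many sheets over each simplex. Over the edges that are not bad, it is a finite covering. Hence a patch with a vertex far from the bad edges contains a lift of a power of an essential loop. So inessential patches lie at bounded distance from the base points. Coning them geodesically keeps the cones bounded too.

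*Step 2: construct $E$.* Start with the full subcomplex of $\tau$ on the vertices of $V(U)$ that lie on no bad edge. Delete the vertices of the inessential components of its intersection with $\partial M^{th}$. Then delete the inessential components of what remains. Call the result $Q$.

Only boundedly many vertices are deleted. Those of the first kind lie near the base points, as for patches. Components of the second kind miss $\partial M^{th}$ and lift to $\mathbb H^3$. They have bounded total boundary area, and hence bounded volume.

Let $E^\circ$ be $Q$ together with the collar over $Q\cap\partial M^{th}$. Let $E$ be the union of $E^\circ$ and the thin pieces.

*Step 3: glue in $E$.* Let $S\subset Y'$ consist of the thin pieces, the part of $K_0$ over $Q$, and the corresponding parts of the cylinders. It maps to $E$. Each component of $S$ contains a thin piece or a finite cover of a component of the 1-skeleton $Q^{(1)}$. So $\beta_0(S)=0$.

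Finite covers are surjective on homology by transfer, and $H_1(Q^{(1)})\to H_1(Q)$ is onto. Also $\dim H_1(E,Q)=0$, because all components of $Q\cap\partial M^{th}$ are essential. So Lemma 1(b) applies to $Y'\cup_SE$.

Discard inessential components. The result is $E$ together with a complex of bounded size near the base points. Its limit is a model. ∎

## 4. Ends and cores

Let $Y$ be a model. Let $p:N\to M_\infty$ be the disjoint union of the covers corresponding to the components of $Y$. The lift $Y\to N$ is 1-connected and embeds $E$, which we now also regard as a subset of $N$.

Call a component of $Y$, or the corresponding component of $N$, *active* unless that component of $Y$ is just a thin piece. There are finitely many active components.

The *cusps* of $N$ are the non-simply connected components of the preimage of the cusps of $M_\infty$. Let $N^{nc}$ be the complement of their interiors. The *vertices* of $N$ are the lifts of vertices.

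**Lemma 4.** *In each active component, $N^{nc}\setminus E$ is, up to a relatively compact set, a finite union of end neighbourhoods $F\times[0,\infty)$. Here $F$ is a compact surface and $\partial F\times[0,\infty)$ lies on the cusps. Each of these ends is of one of two types:*

- *geometrically finite: it faces a component of the conformal boundary homeomorphic to the interior of $F$;*
- *degenerate: it lies in the convex core and is exited by simplicial hyperbolic surfaces of area at most $2\pi|\chi(F)|$, homotopic in the end to a level surface.*

We call these the *free ends*.

*Proof.* Let the component be $\mathbb H^3/A$. Up to a compact set and the cusp boundaries, its intersection with $E\cap N^{nc}$ is a 3-dimensional submanifold with compact frontier. The group $A$ is generated by the groups of the components of this submanifold and finitely many further elements.

Compress the frontier until it is $\pi_1$-injective. This is a compact change, so both properties persist. Now $A$ is a finite graph of groups with finitely generated edge groups. Each complementary component $X$ has finitely generated fundamental group $A'$, generated by the adjacent edge groups and the syllables of the further elements that lie in $A'$.

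The manifold $X$ lifts isometrically to the non-cuspidal part of $\mathbb H^3/A'$, with compact frontier. By tameness [A, CG] and Canary's theorem [Ca], it has finitely many ends, each of one of the stated types in $\mathbb H^3/A'$.

For a geometrically finite end, let $\Delta$ be a corresponding component of the domain of discontinuity $\Omega(A')$. Each point of $\Delta$ has a half-space neighbourhood in the lift of $X$, and $X$ embeds in $\mathbb H^3/A$. So $\Delta$ is also a component of $\Omega(A)$, with the same stabilizer. ∎

A *core* $W\subset N$ is obtained as follows. From each active component, remove the cusps not in $E$, and remove the part of each free end beyond some level surface $F$. From each other component, keep only the thin piece.

Then $W$ is a deformation retract of $N$ and agrees with $E$ outside a compact set. Its transplants $W_i$ are immersed 3-manifolds with essential components. By Lemma 1(a), they have cost at most $k-1$, and $\rho(W_i)\le\rho(Y)$. When we need $W_i$ to be compact, we truncate the cusps of $M_i$.

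The boundary of $W_i$ consists of the surfaces $F$, together with annuli and tori over thin pieces. No $F$ is a disc, since its boundary is essential. No $F$ is a sphere, since the corresponding component of $W_i$ would be a ball. Therefore
$$\sum_F|\chi(F)|=-2\chi(W_i)\le2\beta_1(W_i)\le2k-2.\tag{4.1}$$

For an active component $\mathbb H^3/A$, let $L\subset S^2$ be the set of accumulation points of an $A$-orbit and of the preimage of $E\cap(\mathbb H^3/A)$. Every point of $\Omega(A)$ has a half-space neighbourhood whose image misses the cusps, the convex core and any given compact set. Hence $S^2\setminus L$ is the union of the components of $\Omega(A)$ belonging to geometrically finite free ends.

Let $C\subset N$ be the union of the sets $\operatorname{Hull}(L)/A$. Call a vertex of $N$ *deep* if its closed 1-ball lies in the interior of $C$.

All but finitely many vertices of $E$ are deep. For non-elementary $A$, this holds because $\partial C$ is compact apart from ends running out the cusps. For elementary $A$, the non-cuspidal part has one end. If that end is free, the component contains finitely many vertices of $E$. Otherwise $L=S^2$.

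**Lemma 5.** *There is a universal $c_0$ as follows. Given finitely many deep vertices, some core contains them and all deep vertices of $E$, and has at most $c_0k$ boundary points over the 1-skeleton.*

*Proof.* We may work with smaller cusps, since a diffeomorphism supported within $1/4$ of the cusps restores their size. We first choose level surfaces of controlled area.

In an elementary component with a free end, use the boundary of a very thin tube about the closed geodesic, or a surface just outside the cusp. It can be chosen to miss the 1-skeleton, and the component has no deep vertices.

In any other geometrically finite end, use an equidistant surface just outside $C$. Its area is close to $2\pi|\chi(F)|$.

In a degenerate end, take a simplicial hyperbolic surface beyond $E$ and the given vertices. Truncate it deep in the cusps, so that it lies in some $F\times(s,t)$. If $\partial F\neq\emptyset$, double along the annuli $\partial F\times[s,t]$. Choose a smooth metric on the result that dominates the given one, is close to it near the surface, and is a product near the boundary.

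A least area homotopy equivalence from a closed surface is an embedding [FHS]. This gives an embedded incompressible surface of area at most $5\pi|\chi(F)|$. Remove its trivial intersections with the annuli by surgery, which adds area only near the cusps. Its part in $F\times[s,t]$ is then incompressible and separates top from bottom. So one component is a level surface.

By (4.1), the chosen surfaces have area $O(k)$ within distance $1/2$ of the 1-skeleton. The standard Federer–Fleming averaging argument, applied to isotopies with tracks shorter than $1/4$, makes them meet the 1-skeleton in $O(k)$ points. The required vertices remain inside the core. ∎

**Corollary 6.** *Let $a$ be the number of vertices of $E$ that are not deep. Each vertex of $M_\infty$ has at most $b$ deep preimages. At most $a+a_0$ vertices of $M_\infty\setminus E$ have a deep preimage.*

*Proof.* The cores of Lemma 5 have admissible transplants, and $|V(W_i)\triangle V(U_i)|$ is bounded. Apply (∗) and (2.1). ∎

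## 5. Malnormal models

Call a model *malnormal* if no essential based loop in $M_\infty$ has two distinct closed lifts to $N$.

**Proposition 7.** *Every model can be enlarged, without increasing $\rho$, to a malnormal model with no degenerate free ends.*

*Proof.* Suppose an essential loop has closed lifts at $x\ne x'$. Homotope each lift to a loop from $Y$. Attach an annulus to $Y$ along these two loops, mapped to $M_\infty$ by the two homotopies. By Lemma 1(b), the result is a model with no larger $\rho$. In its cover, $x$ and $x'$ are identified.

There are only countably many such coincidences to remove. So there is a sequence of models $Y=Y^0\subset Y^1\subset\cdots$ whose covers $N^n$ have a direct limit $N^\infty$ with the malnormality property. In particular, every non-simply connected lift of a thin piece to $N^\infty$ lies in $E$. We show that the sequence $N^n$ stabilizes.

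Stabilizers of distinct lifts of thin pieces intersect trivially, so each annulus meets an active component. Hence the number of active components never increases, and we may assume it is constant.

Follow one active component, with groups $A^n$ increasing to $A^\infty$. If $A^\infty$ is elementary, it is finitely generated and carries at most one thin piece. The component then stabilizes and has no degenerate end. So assume that $A^\infty$ is non-elementary.

The sets $L^n$ increase. Let $L^\infty$ be the closure of their union, and put
$$\Omega^n=S^2\setminus L^n,\qquad \Omega^\infty=S^2\setminus L^\infty,\qquad C^\infty=\operatorname{Hull}(L^\infty)/A^\infty.$$

*Step 1: $\partial C^\infty$ is compact apart from finitely many ends running out cusps.*

Each component of $\Omega(A^\infty)$ lies in a component of $\Omega(A^n)$, so it is contained in $L^n$ or disjoint from it. Thus $\Omega^\infty$ is a union of components of $\Omega(A^\infty)$.

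On $\Omega^\infty$, the Poincaré metrics of $\Omega^n$ increase to that of $\Omega^\infty$. Indeed, a limit of universal covering maps of the $\Omega^n$ takes values in $\Omega^\infty$ by Hurwitz's theorem, and the Schwarz lemma applies.

A fundamental set for $A^\infty$ in $\Omega^\infty$ injects into $\Omega^n/A^n$, whose area is at most $4\pi(k-1)$ by (4.1). By monotone convergence, $\Omega^\infty/A^\infty$ has finite area. It is therefore a finite union of surfaces of finite type.

By Ahlfors's lemma, the punctures of these surfaces are parabolic. The corresponding convex hull boundary surfaces have finite area, and their cusps run out cusps of $N^\infty$. These surfaces make up $\partial C^\infty$.

*Step 2: Corollary 6 holds for $C^\infty$.*

Any compact subset of the interior of $\operatorname{Hull}(L^\infty)$ lies in the interior of $\operatorname{Hull}(L^n)$ for large $n$. So any finite set of deep vertices of $C^\infty$ lifts to deep vertices of some $N^n$. The number $a$ does not increase with $n$.

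Hence each vertex of $M_\infty$ has at most $b$ deep preimages in $C^\infty$. Only finitely many vertices outside $E$ have any.

*Step 3: $C^\infty\setminus E$ is relatively compact.*

By Step 1, there is a compact submanifold $Z\subset M_\infty^\circ$ containing those finitely many vertices, the frontier of $E^\circ$, and all points of $M^\circ_\infty$ within distance 2 of $p(\partial C^\infty)$. Enlarge it so that every component $R$ of $M_\infty^\circ\setminus Z$ is unbounded.

Over $R$, the set $C^\infty$ is a covering all of whose vertices are deep. Its degree is at most $b$, and is zero unless $R\subset E$.

If the degree is nonzero, then $R$ contains an essential loop. This is clear if $R$ meets $\partial M_\infty^\circ$ far from $Z$. Otherwise $R$ has compact frontier in $M_\infty$. If it were inessential, it would lift to an unbounded subset of $\mathbb H^3$ with compact frontier, disjoint from its translates. That is impossible, since the deck group is nontrivial.

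A power of this loop has closed lifts to all sheets of $C^\infty$ over $R$, and also to $E$. By malnormality these lifts coincide. So over $M_\infty^\circ\setminus Z$, the set $C^\infty$ lies in $E$.

The set $C^\infty\cap p^{-1}(Z)$ is compact. Indeed, each of its points is at bounded distance from $\partial C^\infty$, on which $p$ is proper, or from one of finitely many deep vertices.

It remains to consider the simply connected lifts $\widetilde T$ of thin pieces. For these, both $C^\infty\cap\partial\widetilde T$ and $\partial C^\infty\cap\widetilde T$ lie in one fixed compact set. So only finitely many such $\widetilde T$ meet $C^\infty$. Each meets it in a compact set. Otherwise $C^\infty$ would contain a neighbourhood of an end of $\widetilde T$, and hence an unbounded part of $\partial\widetilde T$.

*Step 4: the sequence stabilizes.*

By Step 3, $C^\infty$ lies in the union of a compact set and finitely many components of $E$. These components include every thin piece that ever joins our active component, since each such piece meets $C^\infty$.

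Thus $A^\infty$ is generated by finitely many elements and the groups of finitely many components of $E$. All of these are present at a finite stage, so the component stabilizes. A degenerate free end would lie in $C^\infty\setminus E$, contradicting Step 3. ∎

## 6. Proof of Proposition 2

Choose a model with $\rho$ minimal. By Proposition 7, assume it is malnormal and has no degenerate free ends. All cusps of $N$ then lie in $E$.

Choose a core $W$ containing $E$ and the 1-neighbourhood of $C$. It is itself a model with minimal $\rho$. Give $W$ and the untruncated $W_i$ their induced path metrics.

**Lemma 8.** *The universal covers of the components of $W_i$ map to $\mathbb H^3$ by quasi-isometric embeddings, with constants independent of $i$.*

*Proof.* We first prove this for $W$. The universal cover of an elementary component is at bounded path distance from a convex subset of itself, and inactive components are convex. So consider a non-elementary component.

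Its universal cover $\widetilde W\subset\mathbb H^3$ is at bounded path distance from the subset $X$ formed by the 1-neighbourhood of $\operatorname{Hull}(L)$ and the cusp horoballs. These horoballs are disjoint and centred in $L$, so $X$ is quasiconvex. It suffices to join any two points of $X$ at bounded distance by a path in $X$ of bounded length.

If a point of a horoball is at bounded distance from the hull, its ray towards the centre enters the 1-neighbourhood of the hull in bounded time. If it is at bounded distance from a second horoball, then it is at bounded distance from the geodesic joining the two centres, and hence from the hull. These two facts and convexity give the required paths.

So there is $\lambda$ with the following property. A path in $W$ whose lift to $\mathbb H^3$ has endpoints at distance $d$ is homotopic in $W$, rel endpoints, to a path of length at most $\lambda d+\lambda$.

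Now fix $r$. We show that paths of length at most $r$ in $W_i$ have the same property, with constant $2\lambda$. For paths at bounded distance from the base points, transplant the homotopy from $W$.

For any other path, consider the $r$-ball in $\mathbb H^3$ about the initial point of its lift. Any two points of this ball lying over $M_i^\circ$ are joined over $M_i^\circ$ by a path of length bounded in terms of $r$. Such a path misses the frontier of $E_i^\circ$. So either the whole ball lies over $E_i$, or our path stays in a single thin piece. In both cases it is homotopic in $E_i$ to a geodesic.

Thus geodesics in the universal cover of $W_i$ map to $r$-local $(2\lambda,2\lambda)$-quasigeodesics. For $r$ large in terms of $\lambda$, these are uniform global quasigeodesics. ∎

For a component of $W_i$ with group $H$, let $S(H)\subset\mathbb H^3$ be the image of its universal cover. It is $H$-invariant and uniformly quasiconvex.

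**Case 1: $\rho(W)=0$.** Some component $W_i'$ has group $\Gamma_i=\pi_1M_i$. The limit set is $S^2$, so $S(\Gamma_i)$ is uniformly coarsely dense in $\mathbb H^3$.

Let $W'$ be a component of $W$ contributing to $W_i'$. By Lemma 8, any given point of $\mathbb H^3$ is uniformly close to the image of a point of $\widetilde W_i'$ at bounded path distance from a base point in $\widetilde W'$. Passing to the limit, $\widetilde W'$ is coarsely dense in $\mathbb H^3$. So its component of $N$ has no geometrically finite free end, and hence no free end at all.

Since $W_i'$ is not a thin piece, it follows that it has no boundary. So it covers $M_i$. After truncation it is admissible and covers every vertex. Also $V(W_i')=V(W_i)$ differs boundedly from $V(U_i)$. This contradicts (∗).

**Case 2: $\rho(W)\ge1$.** We first check that $X(H)$ lies in a bounded neighbourhood of $S(H)$. By quasiconvexity, we need only consider a point $x$ moved at most $\delta_0$ by some nontrivial $h\in H$.

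If $h$ stabilizes no lifted thin piece, or stabilizes one of bounded radius, then $x$ is near the axis of $h$. This axis is near $S(H)$.

Otherwise $x$ is near a lifted thin piece $\widetilde T$ into which $S(H)$ penetrates very deeply. Since $W_i$ differs from $E_i$ only at bounded depth, and $E_i$ contains whole thin pieces, we get $\widetilde T\subset S(H)$.

Apply Theorem KW to a generating system realizing $\rho(W_i)$. Suppose alternative 3 holds. By minimality, $h_t\neq1$. There are two possibilities:

- If $h_t$ stabilizes a lifted thin piece, replace $h_t$ by that stabilizer, and add a disjoint copy of the piece to $W_i$.
- Otherwise, replace $h_t$ by $\langle h_t\rangle$, and add a circle mapping to its closed geodesic, which has bounded length.

Neither change affects $\beta_1$ or $n+m$. The estimate on $X(H)$ also holds for the new component. So we may repeat, and after at most $m$ such steps alternative 1 or 2 holds.

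We can then attach an arc of bounded length that either joins two components or realizes $h_t$. This raises $\beta_1$ by one and gives a space with $\rho\le\rho(W)-1$. Its cost is therefore at most $k-1$.

Identify the extra thin pieces with those in $E_i$, using Lemma 1(b). If the arc lies unboundedly deep in a thin piece, its endpoints now lie in that piece of $E_i$. In this case map the arc into the piece, using Lemma 1(a).

The remaining added circles and arc have bounded length and lie at bounded distance from $M_i^\circ$. After adding base points, they converge. We obtain a model with smaller $\rho$, a contradiction.

This proves Proposition 2, and hence Theorem A and (2.2). ∎

## 7. An accessibility lemma

The next lemma adapts the weighted folding arguments of Weidmann [We2] and Hill [Hi]. We prove the form we need.

**Lemma 9.** *Let a $k$-generated group $G$ act without inversions on a tree $\mathcal T$. Suppose that:*

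- *each edge stabilizer is a proper subgroup of the stabilizers of both endpoints;*
- *every strictly increasing chain of pointwise stabilizers of finite subtrees containing an edge has at most $h$ terms.*

*Then $\mathcal T/G$ has at most $k3^h$ edges.*

*Proof.* For such a stabilizer $P$, let $d(P)\in\{1,\dots,h\}$ be the largest number of terms in an increasing chain starting at $P$.

A *system* consists of a nonempty invariant set of vertices called *seeds*, an equivariant family of subtrees $\mathcal T_s\ni s$ indexed by the seeds, and an invariant set of *links* making the seeds a connected graph. Links are of two kinds:

- a *short link* $(s,u,s')$ has $s\ne s'$ and a vertex $u\in\mathcal T_s\cap\mathcal T_{s'}$;
- a *long link* $(s,e,s')$ has an edge $e$ running from a vertex of $\mathcal T_s$ to a vertex of $\mathcal T_{s'}$.

The group of a link, or of a pair $(s,e)$ with $e\subset\mathcal T_s$, is the intersection of the stabilizers of its entries. The *weight* of a system is the sum of $3^{d}$ over orbits of links. Its *size* is the sum of $d$ over orbits of long links and of pairs $(s,e)$.

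Take one orbit of seeds $Gs$, and for each generator $g$ not fixing $s$, a short link from $s$ to $gs$. This gives a system of finite size and weight at most $k3^h$. Among systems of finite size, minimize the weight, then the size, then the number of orbits of short links.

*There are no short links.* Suppose $(s,u,s')$ is one, with group $P$. Call the end $s$ *tight* if $s\ne u$ and $G_s\cap G_u=P$, and similarly for $s'$. If neither end is tight, make $u$ a seed and replace the link by $(s,u,u)$ and $(u,u,s')$. Both groups are strictly larger, so the weight drops, a contradiction.

So let $s$ be a tight end, as far from $u$ as possible. Let $e$ be the last edge of $[s,u]$, and let $B\ni u$ be the branch of $\mathcal T_s$ beyond $e$.

Suppose some $g$ has $gs=s'$ and $ge\subset[s',u]$. Then $P\subset G_{s'}\cap G_u\subset gPg^{-1}$. These groups are equal because $d$ is conjugation invariant. So $s'$ is tight, and the choice of $s$ forces $gu=u$. In this case make $u$ a seed and replace the link by $(s,u,u)$. This preserves connectivity and increases none of the three quantities. We may therefore assume there is no such $g$.

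Equivariantly delete $e$ and $B$ from $\mathcal T_s$, and add $B$ to $\mathcal T_{s'}$. This is well defined because $G_s\cap G_e=P$ fixes $s'$. The new $\mathcal T_{s'}$ is connected because $u$ was not deleted from it.

Replace our link by the long link $(s,e,s')$. Reattach to $s'$ every other link attached to $s$ at a vertex of $B$, and discard short links that become loops. The groups of the transferred links and pairs lie in $P$, so they can only grow. Weight and size do not increase, and there are fewer orbits of short links. This is a contradiction.

*The graph $\Xi$, formed from the disjoint union of the $\mathcal T_s$ and the long links, immerses in $\mathcal T$.* Otherwise two of its edges at a vertex of some $\mathcal T_s$ map to the same edge $e$. Equivariantly add $e$ to $\mathcal T_s$, and turn every long link $(s,e,s')$ into a short link, discarding loops. The weight does not increase.

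The size drops, because one of the following holds:

- $e$ was already in $\mathcal T_s$;
- at least two orbits of long links were removed;
- two of the links lay in one orbit, so $G_s\cap G_e$ strictly contains their groups.

This again contradicts minimality.

Since $\Xi$ is connected, it embeds as an invariant subtree. If a vertex were not a seed, its stabilizer would fix the adjacent edge pointing towards $\Xi$ or towards its seed. So every vertex is a seed, and every edge is a long link. The number of edge orbits is at most the weight. ∎

## 8. Proof of Theorem B

In this section, "bounded" means in terms of $k$. By tameness, $M$ is the interior of a compact manifold $\bar M$. Its boundary has total genus at most $k$.

It suffices to find a handle decomposition of $\bar M$ with boundedly many handles. This property is preserved by gluing boundedly many pieces along discs or along closed surfaces of bounded genus. By Grushko's theorem, we may therefore assume that $\partial\bar M$ is incompressible. We may also assume that $M$ is non-elementary.

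**Step 1.** *$\bar M$ is obtained by attaching solid tori to a triangulated manifold $Z$ of bounded valence, whose vertices can be ordered as in (2.2).*

For finite volume, this is (2.2) itself.

Otherwise, choose a pants decomposition of the non-toral boundary that meets every essential annulus. By Thurston's hyperbolization theorem, we can make these curves parabolic. The resulting convex core $C$ is bounded by at most $2k-2$ totally geodesic thrice-punctured spheres. Its double $DC$ has finite volume and rank at most $4k$.

The surface $\partial C$ meets the cusp boundaries of $DC$ orthogonally. It stays away from the 1-neighbourhoods of the tubes among the thin pieces. Otherwise, by reflection symmetry, it would contain a short closed geodesic or an embedded disc of radius 2, and a thrice-punctured sphere contains neither.

Over the thick part, distinct lifts of $\partial C$ are a definite distance apart, because the product of their reflections lies in $\pi_1DC$. So $Z=C\cap(DC)^{th}$, with corners rounded, has bounded geometry.

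Triangulate $Z$ as in §1, and send each vertex to a nearest vertex of $(DC)^{th}$. This map is boundedly finite-to-one and coarsely Lipschitz. The order (2.2) for $DC$ therefore pulls back to the required order.

**Step 2.** *$\bar M$ has a handle decomposition all of whose levels have bounded total genus.*

Attach one handle for each simplex of $Z$, ordering the simplices by their last vertex and then by dimension. Fill in each solid torus as soon as its boundary is complete.

After each vertex, the current boundary consists of boundedly many normal discs and subsurfaces of $\partial Z$. Only boundedly many components of $\partial Z$ are partly covered, since each contains an edge leaving the initial segment. The fully covered components that remain belong to $\partial\bar M$. So the total genus is bounded. Each vertex contributes boundedly many handles, so the intermediate levels are bounded too.

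**Step 3.** *Bounding the number of handles.*

Pass to a thin handle decomposition in the sense of Scharlemann and Thompson [ST, SSS]. This first minimizes the largest complexity of a level, so all levels still have bounded genus. The thin levels are incompressible, and they cut $\bar M$ into pieces that are Heegaard split by components of the thick levels.

Discard surfaces until no piece is a product, or until at most one surface remains. The pieces still have bounded Heegaard genus. So it suffices to bound the number of surfaces when no piece is a product. In that case they all have genus between 2 and some bounded $g_0$.

We apply Lemma 9 to the dual tree. Edge groups are proper in vertex groups because no piece is a product.

By the characteristic submanifold theorem [JS], the intersection of two adjacent edge groups is either trivial or the group of an essential subsurface, possibly an annulus, in each of the two surfaces. The identification between these subsurface groups is induced by a homeomorphism. Moreover, a nontrivial intersection of essential subsurface groups is again one.

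By induction, the stabilizer of a finite subtree is trivial or is an essential subsurface group in each of its edge groups. A strictly increasing chain of these has at most $2g_0$ terms, by Euler characteristic. Lemma 9 now bounds the number of surfaces by $k3^{2g_0}$. This proves the hyperbolic case.

**Closed 3-manifolds.** By Grushko's theorem and geometrization, we may assume that $M$ is irreducible. A Sol manifold is cut by one torus into interval bundles, so it has bounded genus.

In the remaining cases the JSJ splitting is trivial or 4-acylindrical [WZ, Lemma 2.4]. Weidmann's inequality [We1], as stated in [BS, §10], says that the number of edges plus the sum of the ranks of the vertex groups relative to their edge groups is at most $9k$. So there are boundedly many pieces, each of bounded rank.

The hyperbolic pieces have been treated. For a Seifert piece, the base orbifold $O$ has bounded rank. If $O$ is hyperbolic, then $-\chi^{orb}(O)$ is the first $L^2$-Betti number of its group, which is less than its rank. So in every case the genus, boundary components and cone points of $O$ are bounded in number. Hence the piece has boundedly many handles. ∎

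## 9. Proof of Theorem C

We combine the harmonic sweepouts of Hass, Thompson and Thurston [HTT] with the isoperimetric argument of Bachman, Cooper and White [BCW].

Let $B$ be an embedded closed ball of radius $r$ in the interior of the convex core. Choose cusps disjoint from $B$, and a standard compact core $W\supset B$. Theorem B gives a Heegaard surface $\Sigma\subset W$ of genus $g\le g(k)$.

This gives a homotopy of maps $\Sigma\to M$ covering $B$ with multiplicity one. It starts at a map $h_0$ into a graph, and ends at a map onto the union of $\partial W$ and a graph.

Continue the homotopy in $M\setminus B$. Move $\partial W$ onto the convex core boundary in geometrically finite ends, and onto distant simplicial hyperbolic surfaces in degenerate ends. Move the remaining annuli and tori deep into the cusps. After smoothing, we reach a map $h_1$ with
$$\operatorname{area}(h_1)<2\pi|\chi(\partial W)|+1\le4\pi(g-1)+1.$$

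These maps are surjective onto the non-elementary group $\pi_1M$. So for each metric on $\Sigma$ there is a unique harmonic map in their homotopy class [Do]. It depends smoothly on the metric and has area at most $4\pi(g-1)$; see [HTT, §5].

Normalize energy so that it equals area for conformal maps. For $j=0,1$, give $\Sigma$ the pullback of the metric of $M$ by $h_j$, plus a small multiple of a fixed metric. Then $h_j$ has energy less than $4\pi(g-1)+2$. Energy is convex along geodesic homotopies and dominates area. So the geodesic homotopy from $h_j$ to the harmonic map obeys the same area bound.

Now join the two metrics by a path. We obtain a homotopy $h_t$ from $h_0$ to $h_1$ through maps of area at most $4\pi(g-1)+2$. Since $M$ is aspherical and $\pi_1M$ has trivial centre, it is homotopic rel ends to the original homotopy.

Let $u_t:B\to\mathbb Z$ be the multiplicity of the 3-chain swept out up to time $t$. It is $L^1$-continuous in $t$, with $u_0=0$ and $|u_1|=1$. Its total variation is at most $\operatorname{area}(h_t)$.

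At some time, the set $\{u_t\ne0\}$ has half the volume of $B$. The equatorial disc has least area among surfaces bisecting a hyperbolic ball [BCW]. Therefore
$$2\pi(\cosh r-1)\le4\pi(g-1)+2,$$
and so $\cosh r\le2g(k)$. ∎
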